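\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\A{\mathcal{A}}
\def\En{\mathcal{E}}
\def\el{\mathcal{L}}
\def\Fin{\F_{\mathrm{in}}}
\def\Fout{\F_{\mathrm{out}}}
\def\z{\zeta}
\def\uz{\underline{\zeta}}
\def\eps{\varepsilon}
\def\HS{\mathrm{HS}}
\def\one{\mathbf{1}}
\def\wt{\widetilde}

\begin{document}
\title{Rigidity and Tolerance in Gaussian zeroes:\\ exact conditional distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f(z)=\sum a_n\xi_nz^n$ be a Gaussian Taylor series with all $a_n>0$, and let $\D$ be a Borel set containing finitely many of its zeroes. We compute the conditional distribution of the zeroes in $\D$ given the remaining ones. For the planar Gaussian analytic function, this turns the known comparison with a squared Vandermonde density into an identity. For an arbitrary entire $f$, the outside zeroes determine the number of inside zeroes, and their $j$-th power sum whenever $\sum_n a_{n+j}^2/a_n^2=\infty$. Subject to these constraints, the inside zeroes have an explicit, almost everywhere positive density. No regularity of $(a_n)$ is needed, and the rigid moments need not be consecutive. In the unit disk, when $\sum a_n^2=\infty$, there is a dichotomy: the zeroes are fully tolerant, with an explicit conditional density, if $\sum(a_{n+1}/a_n-1)^2<\infty$, and fully rigid otherwise.
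\end{abstract}

\section{Introduction}

Ghosh and Peres \cite{GP} proved that the zeroes of the planar Gaussian analytic function (GAF) outside a bounded open set determine the number and the sum of the zeroes inside, and nothing else. Ghosh \cite{G} then showed that the conditional density of the inside zeroes is comparable to a squared Vandermonde density, and proved the analogous bound for the Ginibre ensemble. For the Ginibre ensemble, Bufetov and Qiu \cite{BQ2} have since computed the density exactly by determinantal methods. For the zeroes of Gaussian entire functions, the best results known to us are still two-sided bounds, for one family of coefficients. The purpose of this paper is to replace these bounds by an exact formula, valid for all positive coefficients.

We begin with the setting and the earlier results. Let $\xi_0,\xi_1,\dots$ be independent standard complex Gaussians, let $a_n>0$ for all $n\ge0$, and put
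\[ f(z)=\sum_{n\ge0}a_n\xi_nz^n. \]
We consider two cases, and write $\Omega$ for the domain of convergence.
\begin{itemize}
\item \emph{The plane:} $a_n^{1/n}\to0$, and $\Omega=\C$.
\item \emph{The disk:} $\limsup a_n^{1/n}=1$ and $\sum a_n^2=\infty$, and $\Omega=\{|z|<1\}$.
\end{itemize}
Let $\F$ be the zero set of $f$. Let $\D\subset\Omega$ be any Borel set that a.s.\ contains finitely many zeroes, for instance a relatively compact one. Put $\Fin=\F\cap\D$, $\Fout=\F\setminus\D$ and $N=|\Fin|$. The vector $\uz$ lists $\Fin$ in uniform random order, and $\rho$ is its conditional distribution given $\Fout$. A quantity is \emph{determined} if it is a.s.\ equal to a measurable function of $\Fout$.

For $\z\in\Omega^m$ we write
\[ \Delta(\z)=\prod_{i<k}(\z_k-\z_i),\qquad p_j(\z)=\sum_i\z_i^j,\qquad P_\z(z)=\prod_i(z-\z_i), \]
and, in the disk, $B_\z(z)=\prod_i\frac{z-\z_i}{1-\bar\z_iz}$. The \emph{outside function} is
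\[ G=f/P_{\uz}\ \text{ in the plane},\qquad G=f/B_{\uz}\ \text{ in the disk}. \]
Its zero set is $\Fout$. We denote by $h[n]$ the $n$-th Taylor coefficient of $h$, and set
\[ \langle g,h\rangle_M=\sum_{n\le M}\frac{g[n]\,\overline{h[n]}}{a_n^2},\qquad \|h\|_M^2=\langle h,h\rangle_M,\qquad \|h\|=\lim_{M\to\infty}\|h\|_M. \]
The letter $Z$ always stands for a normalizing constant, which depends on $\Fout$.

The following result is due to \cite{GP,G} for $\alpha=1$. For general $\alpha$, the rigidity is due to Ghosh and Krishnapur \cite{GK}, and the bounds to Gangopadhyay, Ghosh and Tan \cite{GGT}. We quote it for comparison and do not use it.

\begin{theorem}[\cite{GP,G,GK,GGT}]\label{old}
Let $a_n=(n!)^{-\alpha/2}$ with $\alpha>0$, and let $\D$ be bounded and open, with boundary of measure zero. Then $N$ and $p_j(\uz)$, $1\le j\le\lfloor1/\alpha\rfloor$, are determined. On the set of vectors in $\D^N$ with these power sums, $\rho$ has a density between $\mathfrak m|\Delta|^2$ and $\mathfrak M|\Delta|^2$, where $\mathfrak m,\mathfrak M$ are positive functions of $\Fout$.
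\end{theorem}

For other coefficients, Kiro and Nishry \cite{KN} gave sufficient conditions for the rigidity of some or all power sums, assuming that the covariance kernel is admissible in the sense of Hayman. In the disk with $a_n\equiv1$, the zeroes are determinantal \cite{PV}. There Holroyd and Soo \cite{HS} proved insertion and deletion tolerance, and Bufetov \cite{B} found the conditional distributions.

Our first result identifies the density in the main theorem of \cite{G}.

\begin{theorem}\label{gaf}
Let $a_n=1/\sqrt{n!}$. Then $N$, $s=\sum_i\z_i$ and $|G|$ are determined. For each $z$, with $\gamma$ denoting Euler's constant,
\begin{equation}\label{Gformula}
\log|G(z)|=\lim_{r\to\infty}\Bigg(\frac{r^2-\gamma}{2}-N\log r+\sum_{\omega\in\Fout,\ |\omega|<r}\log\left|\frac{r(z-\omega)}{r^2-\bar\omega z}\right|\Bigg)
\end{equation}
in probability. Almost surely on $\{N\ge2\}$, the density of $\rho$ with respect to Lebesgue measure on $\{\z\in\D^N:\sum\z_i=s\}$ is
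\[ \frac1Z\,|\Delta(\z)|^2\prod_{i=1}^N|G(\z_i)|^2\,\exp\left(-\frac1\pi\int_\C|P_\z(z)-P_*(z)|^2\,|G(z)|^2e^{-|z|^2}\,dz\right). \]
Here $P_*$ is the unique polynomial $z^N-sz^{N-1}+\cdots$ such that $\langle z^kG,P_*G\rangle_M\to0$ as $M\to\infty$ for $0\le k\le N-2$.
\end{theorem}

For general entire $f$, define
\[ J=\Big\{j\ge1:\ \sum_{n\ge0}\frac{a_{n+j}^2}{a_n^2}=\infty\Big\},\qquad \kappa=|J|\in\{0,1,\dots,\infty\}. \]
For $m>\kappa$, consider the map $\mathbf p=(p_j)_{j\in J}:\C^m\to\C^\kappa$ and its level sets $\Sigma_s=\mathbf p^{-1}(s)$. Let $\el_s$ be the surface measure on the regular part of $\Sigma_s$, divided by $\det(\mathbf p'\mathbf p'^*)$, where $\mathbf p'$ is the complex Jacobian matrix. By the coarea formula, Lebesgue measure on $\C^m$ equals $\int\el_s\,ds$. (If $\kappa=0$, then $\el_s$ is just Lebesgue measure.) We will see that $\A_s=\{P_\z:\z\in\Sigma_s\}$ is an affine space of polynomials. Let $V_s=\A_s-\A_s$ be its direction.

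\begin{theorem}\label{plane}
In the plane, the following hold.
\begin{enumerate}
\item[(i)] $N$, $s=(p_j(\uz))_{j\in J}$ and $|G|$ are determined.
\item[(ii)] On $\{N\le\kappa\}$, the configuration $\Fin$ is determined.
\item[(iii)] Almost surely on $\{N>\kappa\}$, we have $\|QG\|<\infty$ for all $Q\in V_s$, there is a unique $P_*\in\A_s$ with $\langle QG,P_*G\rangle_M\to0$ for all $Q\in V_s$, and
\begin{equation}\label{main}
\frac{d\rho}{d\el_s}(\z)=\frac1Z\,|\Delta(\z)|^2\prod_{i=1}^N|G(\z_i)|^2\,e^{-\|(P_\z-P_*)G\|^2}\,\one\{\z\in\D^N\}.
\end{equation}
\end{enumerate}
\end{theorem}

The function $|G|$ fixes $G$ up to a unimodular constant, and neither $P_*$ nor \eqref{main} depends on that constant.

\begin{corollary}\label{cor}
In the plane, the following hold.
\begin{enumerate}
\item[(a)] If $\D$ is bounded and $\partial\D$ has measure zero, then a.s.\ on $\{N>\kappa\}$ the density of $\rho$ with respect to surface measure on $\Sigma_s\cap\D^N$ lies between two positive multiples of $|\Delta|^2$.
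\item[(b)] Let $\D$ have positive measure. If $J$ is finite, then $p_j(\uz)$ is determined if and only if $j\in J$. If $J$ is infinite, then $\Fin$ is determined. The latter holds whenever $f$ has infinite order.
\item[(c)] A finite set of positive integers equals $J$ for some sequence $(a_n)$ if and only if its complement in $\{1,2,\dots\}$ is closed under addition.
\end{enumerate}
\end{corollary}

For $a_n=(n!)^{-\alpha/2}$ we have $J=\{1,\dots,\lfloor1/\alpha\rfloor\}$, so Theorem \ref{old} is recovered. By (c), $J=\{1,3\}$ also occurs. In that case the sum of the inside zeroes and the sum of their cubes are determined, but the sum of their squares is not.

In the disk there are no intermediate levels of rigidity. For $\z\in\Omega^m$ put
\begin{equation}\label{EM}
\En_M(\z;g)=m\log a_M^2+\sum_{n<M}\big(a_n^{-2}-a_M^{-2}\big)\Big(|(B_\z g)[n]|^2-|g[n]|^2\Big).
\end{equation}

\begin{theorem}\label{disk}
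In the disk, $|G|$ is determined, and the following hold.
\begin{enumerate}
\item[(i)] Suppose that $\sum(a_{n+1}/a_n-1)^2<\infty$. Then a.s.\ $\En(\z;G)=\lim_M\En_M(\z;G)$ exists locally uniformly on every $\Omega^m$. For every $m\ge0$, the restriction of $\rho$ to $\D^m$ has Lebesgue density
\[ \frac{1}{Z\,m!}\,\det\left[\frac{G(\z_i)\overline{G(\z_k)}}{\pi(1-\z_i\bar\z_k)}\right]_{i,k=1}^m e^{-\En(\z;G)}, \]
where $Z$ does not depend on $m$.
\item[(ii)] Suppose that $\sum(a_{n+1}/a_n-1)^2=\infty$. Then $\Fin$ is determined.
\end{enumerate}
\end{theorem}

In case (i) the conditional law is therefore equivalent to that of a Poisson process on $\D$. This case contains the hyperbolic GAF $a_n^2=\binom{n+L-1}{n}$ for every $L>0$. For $L=1$ we have $\En=0$, and we obtain an $L$-ensemble, as in \cite{B}. For $a_n=\exp(n^b)$ with $0<b<1$, the zeroes are fully tolerant if $b<1/2$ and fully rigid if $b\ge1/2$.

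\begin{remark}
We do not treat series with vanishing coefficients, or series in the disk with $\sum a_n^2<\infty$. Theorem \ref{disk}(ii) can fail for the latter. If $a_n=\exp(-n^{2/3})$ and $\D=\{|z|<1/2\}$, then either of the first two terms of $f$ can dominate all the others, so both $N=0$ and $N=1$ occur together with $\Fout=\emptyset$.
\end{remark}

Several ingredients have antecedents. Proposition \ref{campbell} is a form of the Kac--Rice formula (see \cite{HKPV}). The recovery of a GAF from its full zero set is due to Peres and Vir\'ag \cite[Theorem 6]{PV} for the hyperbolic GAF, and to \cite[Theorem 1.5]{GP} for the planar one. The passage from Palm measures to conditional measures follows the scheme of \cite{BQ2,B}, and division by Blaschke products is suggested by \cite{BQ1}. Equivalence and singularity of Palm measures of the planar GAF zeroes were studied in \cite{G2}. Unlike \cite{GP,GK,KN}, we do not prove the rigidity of power sums through variances of linear statistics. Instead we resample the inside zeroes and compare Taylor coefficients.

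\section{The General Setup}

We put $h[n]=0$ and $a_n=0$ for $n<0$, and let $\mu$ be the law of a sequence of independent standard complex Gaussians. We will often use that
\begin{equation}\label{orth}
\text{the variables }\ \xi_i\bar\xi_k-\one\{i=k\}\quad(i,k\ge0)\ \text{ are orthonormal.}
\end{equation}
Almost surely $f(0)\ne0$. Also a.s.\ all zeroes are simple, since a multiple zero forces $-a_0\xi_0$ to be one of the countably many critical values of $f-f(0)$.

Let $P$ be a monic polynomial of degree $m$ with roots in $\Omega$. Every function analytic in $\Omega$ is uniquely of the form $Pg+r$, with $g$ analytic and $\deg r<m$. Let $\mu_P$ be the law of the quotient $g$ of $f$ by $P$. The map
\[ \iota_P:g\mapsto\big((Pg)[n]/a_n\big)_{n\ge m} \]
is injective and sends $\mu_P$ to $\mu$. Define the finite measure
\[ \nu_P(dg)=\prod_{n=0}^{m-1}\frac{e^{-|(Pg)[n]|^2/a_n^2}}{\pi a_n^2}\ \mu_P(dg). \]

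\begin{proposition}\label{campbell}
For every Borel function $F\ge0$,
\[ \E\sum_{\z}F(\z,f/P_\z)=\int_{\Omega^m}\int F(\z,g)\,|\Delta(\z)|^2\prod_i|g(\z_i)|^2\,\nu_{P_\z}(dg)\,d\z, \]
where the sum runs over ordered $m$-tuples of distinct zeroes of $f$.
\end{proposition}

\begin{proof}
Write $f=q+t$, where $q$ consists of the terms of degree less than $m$, and condition on $t$. Distinct points $\z_1,\dots,\z_m$ are zeroes of $f$ exactly when $q=q_\z$, the polynomial of degree less than $m$ that interpolates $-t$ at these points. In that case $f=t+q_\z=P_\z g$, where $g$ is the quotient of $t$ by $P_\z$. This quotient has law $\mu_{P_\z}$.

Differentiating $(t+q_\z)(\z_i)=0$ in $\z_k$ gives
\[ (\partial_{\z_k}q_\z)(\z_i)=-\one\{i=k\}\,P_\z'(\z_i)\,g(\z_i). \]
The map from the coefficients of a polynomial to its values at the $\z_i$ has determinant $\Delta(\z)$, and $\prod_i|P'_\z(\z_i)|=|\Delta(\z)|^2$. Hence $\z\mapsto q_\z$ has real Jacobian $|\Delta(\z)|^2\prod_i|g(\z_i)|^2$. Apply the area formula to the Gaussian density of $q$, and average over $t$.
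\end{proof}

In particular, a.s.\ no $m$-tuple of distinct zeroes lies in a given Lebesgue null set. For example, no two zeroes have the same modulus.

Now restrict $F$ to pairs $(\z,g)$ with $\z\in\D^m$ and $g$ zero-free on $\D$. We find that on $\{N=m\}$ the law of $(\uz,f/P_{\uz})$ is
\begin{equation}\label{joint}
\frac1{m!}\,\one\{\z\in\D^m\}\,\one\{g\ne0\text{ on }\D\}\,|\Delta(\z)|^2\prod_i|g(\z_i)|^2\,\nu_{P_\z}(dg)\,d\z.
\end{equation}
Consequently,
\begin{equation}\label{ac}
\text{on $\{N=m\}$, the law of $\big(\uz,(\xi_n)_{n\ge m}\big)$ is absolutely continuous with respect to $d\z\otimes\mu$.}
\end{equation}

\section{Triangular perturbations: abstract setting}

Call an infinite matrix $U=(U_{nk})_{n,k\ge0}$ \emph{triangular} if $U_{nk}=0$ for $k\le n$ and each row is square summable. Then $U\eta$ is defined for $\mu$-a.e.\ sequence $\eta$. Put
\[ X_M(U,\eta)=\sum_{n\le M}\Big(|\eta_n+(U\eta)_n|^2-|\eta_n|^2\Big). \]
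The behaviour of $X_M$ is governed by the Hilbert--Schmidt norm of $U$. The case of finite norm is a standard Gaussian change of variables.

\begin{proposition}\label{hs}
Let $U$ be triangular with $\|U\|_\HS<\infty$. Then $\mu$-a.s.\ $U\eta\in\ell^2$ and $\sum_n(U\eta)_n\bar\eta_n$ converges, so $X_M$ has a finite limit $X$. For every Borel $F\ge0$,
\[ \int F(\eta+U\eta)\,e^{-X}\,d\mu\le\int F\,d\mu. \]
\end{proposition}

\begin{proof}
The mean of $\sum_n|(U\eta)_n|^2$ is $\|U\|_\HS^2$. By \eqref{orth}, the series $\sum_n(U\eta)_n\bar\eta_n$ converges in $L^2$. Its tails form a reverse martingale, because $(U\eta)_n$ depends only on $(\eta_k)_{k>n}$. So it converges a.s.

For fixed $(\eta_k)_{k>M}$, the map $(\eta_n)_{n\le M}\mapsto(\eta_n+(U\eta)_n)_{n\le M}$ is affine with determinant $1$. Therefore $\int F(\eta+U\eta)e^{-X_M}d\mu=\int F\,d\mu$ whenever $F$ depends only on the coordinates up to $M$. Fatou's lemma gives the inequality for cylinder functions, and a monotone class argument extends it to all $F$.
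\end{proof}

In the case of infinite norm, we need to let $U$ depend on $\eta$ in an unknown way. The next theorem is the source of rigidity in the plane.

\begin{theorem}\label{abs}
Let $\mathcal U$ be a finite-dimensional complex vector space of triangular matrices. Let $(U,\eta)$ be any random pair such that $U\in\mathcal U$ and the law of $\eta$ is absolutely continuous with respect to $\mu$. Then $X_M(U,\eta)\to+\infty$ in probability on the event $\{\|U\|_\HS=\infty\}$.
\end{theorem}

The proof is given in Section \ref{absproof}.

\section{Reduction from the outside zeroes to the outside function}\label{reduction}

\begin{proposition}\label{recon}
In both cases $|G|$ is determined, and in the plane so is $N$. The measure $\rho$ equals the conditional distribution of $\uz$ given $G$. If $a_n=1/\sqrt{n!}$, then \eqref{Gformula} holds.
\end{proposition}

\begin{proof}
Let $R\in\{1,\infty\}$ be the radius of $\Omega$, and let $\sigma(r)^2=\sum a_n^2r^{2n}$. Put
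\[ W_r(\theta)=\log\big|f(re^{i\theta})/\sigma(r)\big|+\gamma/2. \]
This variable is centred and square integrable, and its law does not depend on $r$ or $\theta$. Fix $z\in\Omega$. For $r>|z|$, let $Y_r$ be the average of $W_r$ against the Poisson kernel of $\{|w|<r\}$ at $z$. Then $Y_r$ is bounded in $L^2$.

We claim that $Y_r\to0$ weakly in $L^2$ as $r\uparrow R$. We use Gebelein's inequality, a consequence of the Hermite expansion: if $(\eta,\eta')$ is a complex Gaussian vector with standard entries and correlation $\eps$, and $F(\eta)$ is centred, then $\|\E[F(\eta)\mid\eta']\|_2\le|\eps|\,\|F(\eta)\|_2$. It gives, for each fixed $k$,
\[ \big\|\E[Y_r\mid\xi_0,\dots,\xi_k]\big\|_2\le \frac{C}{\sigma(r)}\Big(\sum_{n\le k}a_n^2r^{2n}\Big)^{1/2}\longrightarrow0. \]
In the disk, the convergence holds because $\sum a_n^2=\infty$. This proves the claim.

Define the $\Fout$-measurable quantity
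\[ L_r=\log\sigma(r)-\frac\gamma2+\sum_{\omega\in\Fout,\ |\omega|<r}\log\left|\frac{r(z-\omega)}{r^2-\bar\omega z}\right|. \]
In the Poisson--Jensen formula for $\log|f(z)|$, the inside zeroes contribute $\log|P_{\uz}(z)|-N\log r+o(1)$ in the plane, and $\log|B_{\uz}(z)|+o(1)$ in the disk. Hence a.s., as $r\uparrow R$,
\begin{equation}\label{pj}
\log|G(z)|=L_r-N\log r+Y_r+o(1),
\end{equation}
where the term $N\log r$ may be dropped in the disk.

In the plane, \eqref{pj} shows that $L_r/\log r\to N$ in probability, so $N$ is determined. By Mazur's lemma, suitable convex combinations of the $Y_r$, with radii tending to $R$, converge to $0$ in $L^2$. Taking the same combinations in \eqref{pj} shows that $|G(z)|$ is determined. A countable dense set of points $z$ then determines $|G|$.

If $a_n=1/\sqrt{n!}$, the correlation of $f(re^{i\theta})$ and $f(re^{i\theta'})$ tends to $0$ for $\theta\ne\theta'$. By Gebelein's inequality and dominated convergence, $Y_r\to0$ in $L^2$. This gives \eqref{Gformula}.

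Finally, put $\Theta=G(0)/|G(0)|$. The function $G/\Theta$ is a function of $|G|$ and has zero set $\Fout$. So $G/\Theta$ and $\Fout$ generate the same $\sigma$-algebra, up to null sets. Multiplying $f$ by a unimodular constant preserves its law and its zeroes, so $\Theta$ is independent of $(\uz,G/\Theta)$. Conditioning $\uz$ on $G$ is therefore the same as conditioning it on $\Fout$.
\end{proof}

Given $G$, let $\wt{\uz}$ be a conditionally independent copy of $\uz$, and let $\wt N$ be its length. Put $\wt f=P_{\wt{\uz}}G$ in the plane and $\wt f=B_{\wt{\uz}}G$ in the disk, and write $\wt f=\sum a_n\wt\xi_nz^n$. The pair $(f,\wt f)$ is exchangeable, and $\wt N=N$ in the plane. By Proposition \ref{recon}, a statistic of $\uz$ is determined as soon as it a.s.\ takes the same value at $\uz$ and $\wt{\uz}$.

\section{Conditional distributions in the plane}

\subsection{Overview}

Replacing $P$ by $P+Q$ in $f=PG$ acts on the Gaussian coefficients by a triangular matrix $U_Q$. We first show that $U_Q$ is Hilbert--Schmidt exactly when the replacement preserves the power sums indexed by $J$. Theorem \ref{abs} then excludes all other replacements. Proposition \ref{hs} gives the weight of those that remain.

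\subsection{The matrices $U_Q$}

Let $\Lambda=\{1,2,\dots\}\setminus J$, and put $w_{n,j}=a_{n+j}/a_n$ and $h_j^2=\sum_nw_{n,j}^2$.

\begin{proposition}\label{semigroup}
The set $\Lambda$ is closed under addition, and $\sum_{j\in\Lambda}t^jh_j^2<\infty$ for every $t>0$.
\end{proposition}

\begin{proof}
Since $w_{n,i+j}=w_{n,i}w_{n+i,j}$, we have $h_{i+j}\le h_i\sup_nw_{n,j}\le h_ih_j$. This proves the first claim.

Fix $d\in\Lambda$, if there is one. Then $w_{n,d}\to0$, and $w_{n,kd}$ is a product of $k$ terms of this sequence with distinct indices. So $\sup_nw_{n,kd}\le C_\eps\eps^k$ for every $\eps>0$. Each $j\in\Lambda$ has the form $i+kd$, where $i$ is the least element of $\Lambda$ in its residue class modulo $d$. Thus $h_j\le C_\eps\eps^kh_i$, with finitely many possible $i$. The second claim follows.
\end{proof}

For $\z,\z'\in\C^m$, write $P_\z\sim P_{\z'}$ if $p_j(\z)=p_j(\z')$ for all $j\in J$. Let $P=P_\z$ and $\deg Q<m$. For large $|z|$, expand $Q/P=\sum_{j\ge1}c_jz^{-j}$. The coefficients $c_j$ are linear in $Q$ and grow at most exponentially. Define
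\[ (U_Q)_{n,n+j}=c_jw_{n,j}\qquad(n\ge m,\ j\ge1), \]
with all other entries zero. This is a triangular matrix, with indices starting from $m$.

For entire $g$, Cauchy's formula on a large circle gives $(Qg)[n]=\sum_jc_j(Pg)[n+j]$. That is,
\begin{equation}\label{action}
\iota_{P+Q}\,g=\eta+U_Q\eta,\qquad\text{where }\eta=\iota_Pg.
\end{equation}

\begin{proposition}\label{classes}
The following are equivalent:
\[ \text{(a) } P+Q\sim P;\qquad \text{(b) } c_j=0\text{ for all }j\in J;\qquad \text{(c) } \|U_Q\|_\HS<\infty. \]
In particular, the equivalence classes are affine spaces. If $m\le\kappa$, the class of $P_\z$ is a single point for a.e.\ $\z\in\C^m$.
\end{proposition}

\begin{proof}
If $P+Q=P_{\z'}$, then for large $|z|$,
\[ 1+\sum_{j\ge1}c_jz^{-j}=\exp\Big(\sum_{j\ge1}\frac{p_j(\z)-p_j(\z')}{j}\,z^{-j}\Big). \]
Series in $1/z$ with exponents in $\Lambda$ are closed under multiplication. So $u$ is such a series if and only if $e^u-1$ is, and (a) is equivalent to (b). Next,
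\[ \|U_Q\|_\HS^2=\sum_j|c_j|^2\sum_{n\ge m}w_{n,j}^2, \]
so (b) is equivalent to (c) by Proposition \ref{semigroup}. Condition (b) is linear in $Q$, so the classes are affine.

For distinct $j_1,\dots,j_k\ge1$ with $k\le m$, the determinant $\det(j_l\z_i^{j_l-1})_{i,l\le k}$ is a nonzero polynomial. Hence
\begin{equation}\label{rank}
\text{any $k\le m$ distinct power sums have independent differentials at a.e.\ }\z\in\C^m.
\end{equation}
If $m\le\kappa$, then $m$ of the power sums indexed by $J$ form local coordinates near a.e.\ $\z$. So $P_\z$ is isolated in its class. Being affine, the class is a single point.
\end{proof}

\subsection{Proof of Theorem \ref{plane}(i) and (ii)}

Let $P=P_{\uz}$ and $\wt P=P_{\wt{\uz}}$. Fix $m\ge1$ and consider the event $A=\{N=m,\ \wt P\not\sim P\}$. On $\{N=m\}$, \eqref{action} gives
\[ X_M:=\sum_{n=m}^M\big(|\wt\xi_n|^2-|\xi_n|^2\big)=X_M\big(U_{\wt P-P},(\xi_n)_{n\ge m}\big). \]

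Condition on $N=m$ and on $\uz$. Then $U_{\wt P-P}$ lies in the fixed finite-dimensional space $\{U_Q:\deg Q<m\}$. By \eqref{ac}, the conditional law of $(\xi_n)_{n\ge m}$ is a.s.\ absolutely continuous with respect to $\mu$. On $A$, the matrix $U_{\wt P-P}$ is not Hilbert--Schmidt, by Proposition \ref{classes}. So Theorem \ref{abs} applies, and averaging over $\uz$ gives
\[ \P(A\cap\{X_M>0\})\longrightarrow\P(A). \]
Exchanging $f$ and $\wt f$ preserves $A$ and changes the sign of $X_M$. The left side is therefore at most $\P(A)/2$. Hence $\P(A)=0$.

Thus $\wt P\sim P$ a.s. Together with Proposition \ref{recon}, this proves (i). On $\{N\le\kappa\}$, the class of $P$ is a.s.\ a single point, by \eqref{ac} and Proposition \ref{classes}. So $\wt P=P$ there, which proves (ii). \qed

\subsection{Proof of Theorem \ref{plane}(iii) and Theorem \ref{gaf}}

\begin{proposition}\label{rn}
Let $\A$ be an equivalence class, $V=\A-\A$ and $P\in\A$. For $\nu_P$-a.e.\ $g$ and all $Q\in V$, the norm $\|Qg\|$ is finite and $\langle Qg,Pg\rangle_M$ converges. For every $P'\in\A$,
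\[ \nu_{P'}(dg)=e^{-H(P',P;g)}\nu_P(dg),\qquad H(P',P;g)=\lim_{M\to\infty}\big(\|P'g\|_M^2-\|Pg\|_M^2\big). \]
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{action} and Propositions \ref{hs} and \ref{classes}, applied to a basis of $V$. The inequality in Proposition \ref{hs}, for $U=U_{P'-P}$, says that $e^{-X}\mu_P\le\mu_{P'}$. Including the factors with $n<m$ gives $e^{-H}\nu_P\le\nu_{P'}$. Interchanging $P$ and $P'$ gives $e^{H}\nu_{P'}\le\nu_P$, with $H$ finite $\nu_{P'}$-a.e. The two inequalities force equality.
\end{proof}

Fix $m>\kappa$. For each $s$ with $\A_s\neq\emptyset$, let $P_s\in\A_s$ be the polynomial whose coefficient vector has the least Euclidean norm. Insert $d\z=\int\el_s(d\z)\,ds$ and Proposition \ref{rn} into \eqref{joint}. On $\{N=m\}$, the law of $(s,G,\uz)$ becomes
\[ \frac{ds}{m!}\,\one\{g\ne0\text{ on }\D\}\,\nu_{P_s}(dg)\ \Big[\one\{\z\in\D^m\}\,|\Delta(\z)|^2\prod_i|g(\z_i)|^2\,e^{-H(P_\z,P_s;g)}\,\el_s(d\z)\Big]. \]
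The measure in brackets is therefore a.s.\ finite and nonzero, and its normalization is the conditional law of $\uz$ given $(N,s,G)$. By part (i), $N$ and $s$ are functions of $G$. By Proposition \ref{recon}, this conditional law is $\rho$. The display also shows that the first assertion of Proposition \ref{rn} holds a.s.\ with $P=P_s$ and $g=G$.

It remains to complete the square. The expression $\|QG\|$ is a Hilbert norm on $V_s$. So there is a unique $Q_*\in V_s$ such that
\[ \lim_M\langle QG,P_sG\rangle_M=-\lim_M\langle QG,Q_*G\rangle_M\qquad\text{for all }Q\in V_s. \]
Then $P_*=P_s+Q_*$ is the unique polynomial described in the theorem, and
\[ H(P_\z,P_s;G)=\|(P_\z-P_*)G\|^2-\|Q_*G\|^2. \]
The last term does not depend on $\z$. This proves \eqref{main}.

For $a_n=1/\sqrt{n!}$ we have $J=\{1\}$. The measure $\el_s$ is a constant multiple of Lebesgue measure on $\Sigma_s$, the space $V_s$ consists of the polynomials of degree at most $N-2$, and $\|h\|^2=\pi^{-1}\int|h|^2e^{-|z|^2}dz$. Theorem \ref{gaf} follows. \qed

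\subsection{Proof of Corollary \ref{cor}}

(a) Almost surely there is no zero on $\partial\D$, so $G$ does not vanish on $\overline\D$. By \eqref{ac}, \eqref{rank} and Sard's theorem, $s$ is a.s.\ a regular value of $\mathbf p$. Hence $\det(\mathbf p'\mathbf p'^*)$, the product $\prod|G(\z_i)|^2$ and the exponential in \eqref{main} are continuous and positive on the compact set $\Sigma_s\cap\overline\D^{\,N}$.

(b) Let $J$ be finite and $j\notin J$. By Proposition \ref{campbell}, all factorial moments of $N$ are positive, so $\P(N>\kappa)>0$. For $m>\kappa$ and a.e.\ $s$, \eqref{rank} shows that the restriction of $p_j$ to $\Sigma_s$ has nonzero differential $\el_s$-a.e. Its level sets are then $\el_s$-null. By \eqref{main}, the conditional law of $p_j(\uz)$ has no atoms on $\{N>\kappa\}$. The case $j\in J$ and the case of infinite $J$ are parts (i) and (ii) of Theorem \ref{plane}.

If some $j$ lies in $\Lambda$, the inequality of arithmetic and geometric means gives $a_{i+kj}^2/a_i^2\le(h_j^2/k)^k$. Then $\log(1/a_n)\ge\frac{n}{2j}\log n-O(n)$, so $f$ has order at most $2j$. Thus infinite order forces $\Lambda=\emptyset$.

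(c) Necessity is Proposition \ref{semigroup}. Conversely, let $\Lambda'$ be a cofinite set of positive integers that is closed under addition. Put
\[ a_n=\exp\Big(-n^2-\sum_{k\ge1}4^k\,\one\big\{n-2^k\in\Lambda'\cup\{0\}\big\}\Big). \]
If $j\in\Lambda'$, no indicator decreases when $n$ is replaced by $n+j$, so $w_{n,j}\le e^{-2nj}$. If $j\notin\Lambda'$ and $n=2^k$ is large, only the $k$-th indicator changes, so $w_{n,j}=\exp(n^2-2nj-j^2)\to\infty$. Hence $\Lambda=\Lambda'$. \qed

\section{Conditional distributions in the disk}

\subsection{Estimates for the energy}

In this subsection and the next, assume that $\sum(a_{n+1}/a_n-1)^2<\infty$. Put $\beta_n=a_n^{-2}$ and $\delta_n=\beta_{n+1}/\beta_n-1$, so that $(\delta_n)\in\ell^2$. For every $\eps>0$ and all $k\in\mathbb Z$,
\begin{equation}\label{slow}
\sup_{n\ge0}\frac{a_{n+k}^2}{a_n^2}\le C_\eps e^{\eps|k|},\qquad \sum_{n\ge0}\Big(\frac{a_{n+k}^2}{a_n^2}-1\Big)^2\le C_\eps e^{\eps|k|}.
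\end{equation}
The first bound holds because $\delta_n\to0$. For the second, at most $|k|$ terms have $n+k<0$. In the other terms, telescope $a_i^2-a_{i+1}^2=\delta_ia_{i+1}^2$ between $n$ and $n+k$, and use Cauchy--Schwarz and the first bound with a smaller $\eps$.

For a single point $\z\in\Omega$, let $u=g/(1-\bar\z z)$. Then $g[n]=u[n]-\bar\z u[n-1]$ and $(B_\z g)[n]=u[n-1]-\z u[n]$. Hence
\begin{equation}\label{identity}
|u[n-1]-\z u[n]|^2-|u[n]-\bar\z u[n-1]|^2=(1-|\z|^2)\big(|u[n-1]|^2-|u[n]|^2\big)
\end{equation}
is the difference appearing in \eqref{EM}. Summation by parts gives
\begin{equation}\label{onepoint}
\En_M(\z;g)=\log a_M^2+(1-|\z|^2)\sum_{n<M}(\beta_{n+1}-\beta_n)|u[n]|^2.
\end{equation}
For $\z\in\Omega^m$, let $B_{<i}$ be the Blaschke product with zeroes $\z_1,\dots,\z_{i-1}$. Directly from \eqref{EM},
\begin{equation}\label{cocycle}
\En_M(\z;g)=\sum_{i=1}^m\En_M(\z_i;B_{<i}\,g).
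\end{equation}

\begin{proposition}\label{energy}
Almost surely, for every $m$, each term of \eqref{cocycle} with $g=f$ converges locally uniformly on $\Omega^m$ as $M\to\infty$.
\end{proposition}

\begin{proof}
For $k,l\ge0$ put
\[ T^M_{kl}=\sum_{n<M}(\beta_{n+1}-\beta_n)f[n-k]\,\overline{f[n-l]}+\one\{k=l\}\log a_M^2. \]
Let $e_i=\sqrt{1-|\z_i|^2}\,B_{<i}/(1-\bar\z_iz)$. Since $|B_{<i}|=1$ on the unit circle, $\sum_k|e_i[k]|^2=1$. So \eqref{onepoint} gives
\[ \En_M(\z_i;B_{<i}f)=\sum_{k,l\ge0}e_i[k]\,\overline{e_i[l]}\,T^M_{kl}. \]
The coefficients $e_i[k]$ decay geometrically, locally uniformly in $\z$. It is thus enough to show that each $T_{kl}^M$ converges a.s., and that $\E\sup_M|T^M_{kl}|\le C_\eps e^{\eps(k+l)}$ for every $\eps>0$.

We have
\[ T^M_{kl}-\E T^M_{kl}=\sum_{\max(k,l)\le n<M}\delta_n\frac{a_{n-k}a_{n-l}}{a_n^2}\big(\xi_{n-k}\bar\xi_{n-l}-\one\{k=l\}\big). \]
This is a martingale in $M$, with variance at most $C_\eps e^{\eps(k+l)}$ by \eqref{orth} and \eqref{slow}. The martingale convergence theorem and Doob's inequality apply to it. The mean $\E T_{kl}^M$ vanishes for $k\ne l$, and
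\[ \E T^M_{kk}=\log a_0^2+\sum_{n<M}\big(\delta_n-\log(1+\delta_n)\big)+\sum_{n<M}\delta_n\Big(\frac{a_{n-k}^2}{a_n^2}-1\Big). \]
Both series converge absolutely, with the required bound, by \eqref{slow} and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Theorem \ref{disk}(i)}

For $\z\in\Omega$ define
\[ \lambda(\z;g)=\frac{|g(\z)|^2}{\pi(1-|\z|^2)}\,e^{-\En(\z;g)}, \]
with $\lambda=0$ if $\En(\z;g)=\lim_M\En_M(\z;g)$ does not exist as a finite number.

\begin{proposition}\label{gnz}
For every Borel $F\ge0$,
\[ \E\sum_{\z\in\F}F(\z,f/B_\z)=\int_\Omega\E\big[F(\z,f)\,\lambda(\z;f)\big]\,d\z. \]
\end{proposition}

\begin{proof}
Fix $\z$. Let $\nu=\nu_{z-\z}$, and let $\mu'$ be the law of $f/(1-\bar\z z)$. Write $u_n=u[n]$ for the coefficients of a function $u$. Under $\mu'$, the vector $(u_0,\dots,u_M)$ has density
\[ \prod_{n=0}^M\frac{\beta_n}{\pi}e^{-\beta_n|u_n-\bar\z u_{n-1}|^2}. \]
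Under $\mu_{z-\z}$ we have $u_{n-1}-\z u_n=a_n\xi_n$ for $n\ge1$. The coefficient $u_M=\sum_{k\ge0}\z^ka_{M+1+k}\xi_{M+1+k}$ is independent of $\xi_1,\dots,\xi_M$; call its variance $v_M$. So the corresponding density for $\nu$ is
\[ \frac{e^{-|u_M|^2/v_M}}{\pi v_M}\prod_{n=0}^M\frac{\beta_n}{\pi}e^{-\beta_n|u_{n-1}-\z u_n|^2}. \]
Put $y_M=(1-|\z|^2)\beta_Mv_M$ and $g=(1-\bar\z z)u$. By \eqref{identity} and \eqref{onepoint}, the second density divided by the first is
\[ \frac{1-|\z|^2}{\pi y_M}\exp\Big(-\En_M(\z;g)+(1-y_M^{-1})(1-|\z|^2)\beta_M|u_M|^2\Big). \]
By \eqref{slow} and dominated convergence, $y_M\to1$. Also by \eqref{slow}, $\beta_M|u_M|^2$ has bounded mean under $\mu'$. By Proposition \ref{energy}, the ratio therefore tends in $\mu'$-probability to $\pi^{-1}(1-|\z|^2)e^{-\En(\z;g)}$, which is positive.

By martingale convergence, this limit is the density of the absolutely continuous part of $\nu$ with respect to $\mu'$. So $\nu$ and $\mu'$ are not mutually singular. The Feldman--H\'ajek theorem states that two Gaussian measures on the same locally convex space are either equivalent or mutually singular \cite[Theorem 2.7.2]{Bo}. Since $\nu$ is equivalent to the Gaussian measure $\mu_{z-\z}$, we conclude that
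\[ \nu(du)=\pi^{-1}(1-|\z|^2)\,e^{-\En(\z;g)}\,\mu'(du). \]
Now apply Proposition \ref{campbell} with $m=1$. We have $|u(\z)|^2=|g(\z)|^2/(1-|\z|^2)^2$, and $g$ has the law of $f$ under $\mu'$. This gives the formula.
\end{proof}

We iterate, removing first $\z_m$, then $\z_{m-1}$, and so on. For the sum over ordered $m$-tuples of distinct zeroes, this gives
\[ \E\sum_\z F(\z,f/B_\z)=\int_{\Omega^m}\E\big[F(\z,f)\lambda_m(\z;f)\big]\,d\z,\qquad \lambda_m(\z;g)=\prod_{i=1}^m\lambda(\z_i;B_{<i}\,g). \]
Cauchy's determinant formula reads
\[ \det\Big[\frac1{1-\z_i\bar\z_k}\Big]_{i,k=1}^m=\prod_{i=1}^m\frac{|B_{<i}(\z_i)|^2}{1-|\z_i|^2}. \]
Together with \eqref{cocycle} and Proposition \ref{energy}, it shows that a.s.
\[ \lambda_m(\z;f)=\det\left[\frac{f(\z_i)\overline{f(\z_k)}}{\pi(1-\z_i\bar\z_k)}\right]_{i,k=1}^me^{-\En(\z;f)}. \]
As in \eqref{joint}, for every $m\ge0$ the law of $(\uz,G)$ on $\{N=m\}$ is
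\[ \frac1{m!}\,\one\{\z\in\D^m\}\,\lambda_m(\z;g)\,d\z\ \ \one\{g\ne0\text{ on }\D\}\,\P(f\in dg), \]
where $\lambda_0=1$. The law of $G$ is thus absolutely continuous with respect to that of $f$, so Proposition \ref{energy} applies to $G$. The display also identifies the conditional law of $\uz$ given $G$. Proposition \ref{recon} completes the proof. \qed

\subsection{Proof of Theorem \ref{disk}(ii)}

Take $\wt f$ as in Section \ref{reduction}, and suppose that $B_{\wt{\uz}}\ne B_{\uz}$ with positive probability. We show that $\sum(a_{n+1}/a_n-1)^2<\infty$. Put $x_n=a_n^2$.

\medskip\noindent\emph{Step 1: approximate recurrences for $(x_n)$.}
Let $\mathcal I$ be the set of Laurent polynomials $\sum_lr_lt^l$ for which there are $K$ and $(\eps_n)\in\ell^2$ with
\[ \Big|\sum_lr_lx_{n-l}\Big|\le\eps_n\max_{|k|\le K}x_{n+k}\qquad(n\ge0). \]
Since $K$ may be increased, $\mathcal I$ is closed under sums and under multiplication by $t^{\pm1}$. So it is an ideal in $\C[t,t^{-1}]$.

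Clearing denominators in $B_{\wt{\uz}}f=B_{\uz}\wt f$ gives $Af=\wt A\wt f$. Here $A$ and $\wt A$ are random polynomials of degree at most $N+\wt N$, with coefficients bounded by $2^{N+\wt N}$, and
\[ \phi:=A/\wt A=B_{\wt{\uz}}/B_{\uz}. \]
For $j\in\mathbb Z$ define the random polynomial
\[ S_j(t)=\sum_l\Big(A[l+j]\,\overline{A[l]}-\wt A[l+j]\,\overline{\wt A[l]}\Big)t^l. \]
We claim that a.s.\ every $S_j$ lies in $\mathcal I$.

Fix $j$ and $K$, and let $Y$ be a bounded random variable that vanishes off $\{N+\wt N\le K\}$. Expand
\[ (Af)[n+j]\,\overline{(Af)[n]}=\sum_{k,l}A[k]\,\overline{A[l]}\,a_{n+j-k}\,a_{n-l}\,\xi_{n+j-k}\bar\xi_{n-l}. \]
For fixed $k$ and $l$, \eqref{orth} and Bessel's inequality show that
\[ \E\Big[YA[k]\,\overline{A[l]}\,\big(\xi_{n+j-k}\bar\xi_{n-l}-\one\{k=l+j\}\big)\Big] \]
is square summable in $n$. Hence, for some $(\eps_n)\in\ell^2$,
\[ \Big|\E\Big[Y(Af)[n+j]\,\overline{(Af)[n]}\Big]-\sum_l\E\Big[YA[l+j]\,\overline{A[l]}\Big]x_{n-l}\Big|\le\eps_n\max_{|k|\le K+|j|}x_{n+k}. \]
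The same holds for $\wt A\wt f$, which equals $Af$. Subtracting gives $\E[YS_j]\in\mathcal I$.

Let $\ell$ be a linear functional on polynomials of degree at most $K$ that vanishes on those in $\mathcal I$. Then $\E[Y\ell(S_j)]=0$ for all $Y$ as above, so $\ell(S_j)=0$ a.s.\ on $\{N+\wt N\le K\}$. Finitely many such functionals define the subspace in question, and $K$ is arbitrary. The claim follows.

\medskip\noindent\emph{Step 2: $t-1\in\mathcal I$.}
Fix an outcome such that $\phi$ is not constant, all $S_j$ lie in $\mathcal I$, and neither $f$ nor $\wt f$ has a zero at the origin or two zeroes of equal modulus. Write $h^\#(z)=\overline{h(\bar z)}$. Since $|\phi|=1$ on the unit circle, $\phi^\#(z)=1/\phi(1/z)$. Therefore
\[ \sum_jS_j(t)z^j=A(z)A^\#(t/z)-\wt A(z)\wt A^\#(t/z)=\wt A(z)\wt A^\#(t/z)\Big(\frac{\phi(z)}{\phi(z/t)}-1\Big). \]
Suppose that $t\ne0$ is a common root of the $S_j$. Then $\phi(z)=\phi(z/t)$. The zeroes and poles of $\phi$ form a finite nonempty subset of $\C\setminus\{0\}$ that is invariant under multiplication by $t$, so $|t|=1$.

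Now $\phi$ has a zero or a pole at some $w\in\Omega$, and it has one of the same kind at $tw$. These points are both zeroes of $\wt f$, or both zeroes of $f$. Hence $t=1$.

The value $t=1$ is a common root. It is not a common double root, because the $t$-derivative of $\phi(z)/\phi(z/t)$ at $t=1$ is $z\phi'(z)/\phi(z)\not\equiv0$. So the greatest common divisor of the $S_j$ in the principal ideal domain $\C[t,t^{-1}]$ is $t-1$, and $t-1\in\mathcal I$. That is, for some $K$ and $(\eps_n)\in\ell^2$,
\begin{equation}\label{rec}
|x_n-x_{n-1}|\le\eps_n\max_{|k|\le K}x_{n+k}.
\end{equation}

\medskip\noindent\emph{Step 3: removing the maximum.}
For each $n$, choose $i=i(n)\ge0$ maximizing $x_i2^{-|i-n|}$. This is possible because $\limsup x_i^{1/i}=1$. For the same reason $2^ix_i$ is unbounded, so $i(n)\to\infty$. By maximality, $x_{i+k}\le2^{|k|}x_i$ for all $k$.

If $i\ne n$, the neighbour $i'$ of $i$ on the side of $n$ satisfies $x_{i'}\le x_i/2$. But \eqref{rec} gives
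\[ |x_{i'}-x_i|\le2^{K+1}\max(\eps_i,\eps_{i+1})\,x_i, \]
which contradicts this when $i$ is large. Hence $i(n)=n$ for all large $n$. For such $n$, \eqref{rec} gives $|x_{n-1}/x_n-1|\le2^K\eps_n$. Therefore $\sum(a_{n+1}/a_n-1)^2<\infty$. \qed

\section{Proof of Theorem \ref{abs}}\label{absproof}

Let $E_0\subset\{\|U\|_\HS=\infty\}$ be an event of positive probability. Choose a subspace $\mathcal U_0\subset\mathcal U$ of least dimension such that $E=E_0\cap\{U\in\mathcal U_0\}$ has positive probability. Up to a null set, $\{\|U\|_\HS=\infty\}$ is a countable disjoint union of events $E$ obtained in this way, so it is enough to treat one of them. Conditioning on $E$ preserves the absolute continuity of the law of $\eta$. Replacing $\mathcal U$ by $\mathcal U_0$, we may thus assume that $\|U\|_\HS=\infty$ a.s.\ and that
\begin{equation}\label{generic}
\P(U\in\mathcal U')=0\quad\text{for every proper subspace }\mathcal U'\subset\mathcal U.
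\end{equation}

Choose a basis $U_1,\dots,U_d$ of $\mathcal U$, and write $U=\sum_bq_bU_b$ with $q\in\C^d$ random. Let $\pi_M$ be the projection onto the coordinates $0,\dots,M$. Then
\[ \tau_M:=\sum_b\|\pi_MU_b\|_\HS^2\longrightarrow\infty. \]
Let $W_M$ be the matrix with columns $\pi_MU_b\eta$, and put $\Gamma_M=W_M^*W_M/\tau_M$. We have
\begin{equation}\label{split}
\frac{X_M(U,\eta)}{\tau_M}=q^*\Gamma_Mq+\frac2{\tau_M}\,\mathrm{Re}\sum_bq_b\sum_{n\le M}(U_b\eta)_n\bar\eta_n.
\end{equation}
By \eqref{orth}, each inner sum has second moment at most $\tau_M$ under $\mu$. By absolute continuity, the last term of \eqref{split} tends to $0$ in probability.

Under $\mu$, the variable $\operatorname{tr}\Gamma_M$ has the law of $\sum_i\alpha_i|\xi_i|^2$, with $\alpha_i\ge0$ and $\sum\alpha_i=1$. So the positive semidefinite matrices $\Gamma_M$ are tight, and for $t>0$,
\[ \int e^{-t\operatorname{tr}\Gamma_M}\,d\mu=\prod_i\frac1{1+t\alpha_i}\le\frac1{1+t}. \]
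Every subsequence therefore has a further subsequence along which $\Gamma_M$ converges in law under $\mu$ to a matrix $\Gamma$, with $\Gamma\ne0$ a.s. We work along this subsequence.

We next show that $\Gamma_M$ is asymptotically independent of $q$ (this is mixing in the sense of R\'enyi). Replace $\eta_0,\dots,\eta_k$ by zero. By triangularity, this affects only the first $k$ rows of $W_M$, and these rows do not depend on $M$ once $M\ge k$. Since $\tau_M\to\infty$, the change in $\Gamma_M$ tends to $0$ a.s. Hence, for bounded Lipschitz $\varphi$,
\[ \int Y\varphi(\Gamma_M)\,d\mu\longrightarrow\E\varphi(\Gamma)\int Y\,d\mu \]
whenever $Y$ is a bounded function of finitely many coordinates. By density, the same holds for all $Y\in L^1(\mu)$.

Take $Y$ to be $\E[\psi(q)\mid\eta]$ times the density of the law of $\eta$, where $\psi$ is bounded and continuous. We obtain
\[ \E[\psi(q)\varphi(\Gamma_M)]\longrightarrow\E\psi(q)\,\E\varphi(\Gamma). \]
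Thus $(q,\Gamma_M)$ converges in law to $(q,\Gamma)$, with $\Gamma$ independent of $q$.

The kernel of $\Gamma$ is a.s.\ a proper subspace of $\C^d$. By independence and \eqref{generic}, $q^*\Gamma q>0$ a.s. So \eqref{split} shows that $X_M/\tau_M$ converges in law to a strictly positive variable, and $X_M\to+\infty$ in probability along our subsequence. Since the original subsequence was arbitrary, the theorem follows. \qed

\begin{thebibliography}{HKPV}
\bibitem[Bo]{Bo} V.~I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.
\bibitem[B]{B} A.~I. Bufetov, The conditional measures for the determinantal point process with the Bergman kernel, arXiv:2112.15557.
\bibitem[BQ1]{BQ1} A.~I. Bufetov and Y. Qiu, Determinantal point processes associated with Hilbert spaces of holomorphic functions, \emph{Comm. Math. Phys.} 351 (2017), 1--44.
\bibitem[BQ2]{BQ2} A.~I. Bufetov and Y. Qiu, Conditional measures of generalized Ginibre point processes, \emph{J. Funct. Anal.} 272 (2017), 4671--4708.
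\bibitem[GGT]{GGT} U. Gangopadhyay, S. Ghosh and K.~A. Tan, Approximate Gibbsian structure in strongly correlated point fields and generalized Gaussian zero ensembles, \emph{Comm. Pure Appl. Math.}; arXiv:2211.01940.
\bibitem[G1]{G} S. Ghosh, Rigidity and tolerance in Gaussian zeroes and Ginibre eigenvalues: quantitative estimates, arXiv:1211.3506.
\bibitem[G2]{G2} S. Ghosh, Palm measures and rigidity phenomena in point processes, arXiv:1509.00898.
\bibitem[GK]{GK} S. Ghosh and M. Krishnapur, Rigidity hierarchy in random point fields: random polynomials and determinantal processes, arXiv:1510.08814.
\bibitem[GP]{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, \emph{Duke Math. J.} 166 (2017), 1789--1858.
\bibitem[HS]{HS} A.~E. Holroyd and T. Soo, Insertion and deletion tolerance of point processes, \emph{Electron. J. Probab.} 18 (2013), 1--24.
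\bibitem[HKPV]{HKPV} J.~B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.
\bibitem[KN]{KN} A. Kiro and A. Nishry, Rigidity for zero sets of Gaussian entire functions, \emph{Electron. Commun. Probab.} 24 (2019), 1--9.
\bibitem[PV]{PV} Y. Peres and B. Vir\'ag, Zeros of the i.i.d.\ Gaussian power series: a conformally invariant determinantal process, \emph{Acta Math.} 194 (2005), 1--35.
\end{thebibliography}

\end{document}
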